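\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathbb S}
\newcommand{\D}{\mathcal D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\title{An overdetermined problem on spherical annuli\\ and the uniqueness of capillary catenoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\Delta\xi+2\xi=0$ on an annulus $\Omega\subset\s^2$, where $\xi$ and its inner normal derivative equal constants $a_i$ and $b_i>0$ on each boundary component. We prove that every solution with $a_1,a_2\le0$ is rotationally symmetric, and that this fails for every small positive value of $a_1=a_2$ when $b_1=b_2=1$. Geometrically, an embedded capillary minimal annulus in the unit ball with contact angle at most $\pi/2$ is a piece of a catenoid, and $\pi/2$ cannot be replaced by a larger number. The boundary curves may also lie on two different spheres. The proof uses the Floquet theory of a Hill equation attached to the surface.
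\end{abstract}

\section{Introduction}

Prescribing both Dirichlet and Neumann data for an elliptic equation places strong restrictions on the domain. The basic example is Serrin's theorem \cite{Se}: a bounded Euclidean domain whose torsion function has constant normal derivative is a ball. Serrin proved it by moving planes, and Weinberger \cite{We} by means of a $P$-function. On the sphere the moving plane method needs the domain to lie in a hemisphere, so it says nothing about an annulus that winds around an equator.

This paper concerns annuli $\Omega\subset\s^2$, with $\partial\Omega=\Gamma_1\cup\Gamma_2$, that carry a solution of
\begin{equation}\label{OEP}
\left\{\begin{array}{ll}
\Delta\xi+2\xi=0&\text{in }\Omega,\\[1mm]
\xi=a_i,\quad \partial\xi/\partial\nu=b_i&\text{along }\Gamma_i,\quad i=1,2.
\end{array}\right.
\end{equation}
Here $\nu$ is the inner normal and $a_i,b_i$ are constants. Souam \cite{So1} observed that $X(x)=\nabla\xi(x)+\xi(x)x$ is then a branched minimal surface that meets spheres centered at the origin at constant angles. The angles are right angles when $a_i=0$. This links \eqref{OEP} with the critical catenoid conjecture \cite{Ni,FL}.

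Espinar and Mar\'in \cite[Theorem A]{EM}, building on \cite{ABM}, proved that a positive solution with $a_1=a_2=0$ is rotationally symmetric provided that it has infinitely many maximum points. The critical catenoid conjecture has since been proved by Parise and Zhu \cite{PZ} and, independently, by Chodosh and Gianocca \cite{CG}. Both proofs show that the first Steklov eigenvalue equals one, so that a theorem of Fraser and Schoen \cite{FS} applies. From this, Parise and Zhu \cite{PZ} and Souam \cite{So2} deduced the symmetry of solutions of \eqref{OEP} when $a_1=a_2=0$ and $b_1=b_2$. In the opposite direction, Fern\'andez, Hauswirth and Mira \cite{FHM} constructed embedded capillary minimal annuli in the ball that are not rotational, which answered a question of Wente \cite{W2}. Nonrotational solutions with zero Dirichlet data and many boundary components appear in \cite{HKM}.

We remove the hypothesis on maximum points for arbitrary $b_1,b_2>0$, allow all nonpositive Dirichlet data, and show that the symmetry ends exactly at zero.

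\begin{quote}
\textbf{Theorem A}: \emph{Let $\Omega\subset\s^2$ be an annulus with $\mathcal C^2$ boundary.
\begin{enumerate}
\item[(i)] If $\xi\in\mathcal C^2(\overline\Omega)$ solves \eqref{OEP} with $a_1,a_2\le0$ and $b_1,b_2>0$, then $\Omega$ is bounded by two parallel circles and $\xi$ is rotationally symmetric.
\item[(ii)] For every sufficiently small $a>0$, some annulus carries a positive solution of \eqref{OEP} with $a_1=a_2=a$ and $b_1=b_2=1$ that is not rotationally symmetric.
\end{enumerate}}
\end{quote}

\begin{remark}
Suppose that $\Delta\xi+2\xi=0$ in an annulus $\Omega$, that $\xi=0$ on $\partial\Omega$, and that $|\nabla\xi|$ is positive and locally constant there. By domain monotonicity the second Dirichlet eigenvalue of $\Omega$ exceeds $2$, so $\xi$ has a sign (this observation is \cite[Lemma 2.1]{So2}). Hence (i) applies to $\xi$ or $-\xi$. Thus \cite[Theorem A]{EM} holds with no assumption on the maximum points or on the sign.
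\end{remark}

Part (i) comes from a theorem on minimal annuli in which the two spheres are arbitrary. The contact angles in the statement are defined in Section \ref{s2}; the value $\pi/2$ is the free boundary case.

\begin{quote}
\textbf{Theorem B}: \emph{Let $\Sigma$ be a compact immersed minimal annulus in $\R^3$. Suppose that each boundary component is a simple curve along which $\Sigma$ meets a sphere from the inside with constant contact angle $\gamma_i\le\pi/2$. Then $\Sigma$ is a piece of a catenoid bounded by two parallel circles.}
\end{quote}

For orthogonal contact with concentric spheres, this is \cite[Theorem B]{EM} without its hypothesis on the critical points of the support function. For a single sphere we obtain a sharp statement.

\begin{quote}
\textbf{Corollary C}: \emph{Let $\Sigma$ be a compact minimal annulus embedded in the unit ball, whose boundary curves bound disjoint disks $D_1,D_2\subset\s^2$. If $\Sigma$ makes a constant angle $\gamma_i\in(0,\pi/2]$ with $D_i$ for $i=1,2$, then $\Sigma$ is a piece of a catenoid. For every $\gamma>\pi/2$ close enough to $\pi/2$ there is a nonrotational embedded example with $\gamma_1=\gamma_2=\gamma$.}
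\end{quote}

\begin{remark}
Steklov eigenvalues and the results of \cite{FS,PZ,CG} are not used, so the case $\gamma_1=\gamma_2=\pi/2$ is a new proof of the critical catenoid conjecture. We do not classify the annuli with obtuse contact angle.
\end{remark}

The proof rests on the integrability of the capillary boundary condition, an idea that goes back to Sklyanin \cite{Sk}. It was used to obtain finite type results by Kilian and Smith \cite{KS} for the sinh-Gordon equation (see also \cite{Ki}), and by Cerezo, Fern\'andez and Mira \cite{CFM} for planar Serrin domains. The Hermitian forms $H_i$ below play the role of Sklyanin's $K$-matrices. For the relation between minimal surfaces and the KdV equation, see \cite{CKS}. The new steps are to show that convexity of the boundary makes the spectrum real, and to derive an integral identity that rules out all spectral gaps when $\gamma_i\le\pi/2$. The examples in Theorem A(ii) belong to the class of surfaces with spherical curvature lines studied in \cite{W1,FHM}. What we prove about them is that they stay embedded, with injective Gauss map, along a family whose contact angle tends to $\pi/2$.

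\subsection{Organization of the paper}

Section \ref{s2} recalls the rotational solutions and reduces the geometry to a boundary value problem for the Liouville equation. In Section \ref{s3} we introduce Hill's equation and describe its spectrum. Section \ref{s4} compares the two boundary components and proves the main rigidity result, Theorem \ref{main}. Theorem A is proved in Section \ref{s5}, and Theorem B and Corollary C in Section \ref{s6}.

\section{The model solutions}\label{s2}

\subsection{Rotationally symmetric solutions}

In terms of the height $r\in(-1,1)$ on $\s^2$, the rotational solutions of $\Delta\xi+2\xi=0$ are
\[
\xi=\alpha\,(1-r\operatorname{artanh}r)+\beta r,\qquad \alpha,\beta\in\R .
\]
For $\alpha>0$ this is the support function of a vertical catenoid. It is concave in $r$ and has exactly two zeros. Restricting it to the band between its zeros gives the model solutions of \cite[Proposition 2.1]{EM}. Restricting it to a wider band gives solutions of \eqref{OEP} with $a_i<0<b_i$.

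\subsection{Geometric interpretation}

Let $X:\Sigma\to\R^3$ be a minimal immersion of a compact annulus, smooth up to the boundary $\zeta_1\cup\zeta_2$. Write $N$ for a unit normal and $\eta$ for the outer unit conormal.

\begin{definition}
We call $\Sigma$ a \emph{capillary annulus} if there are $c_i\in\R^3$, $a_i\in\R$ and $b_i>0$ such that
\begin{equation}\label{cap}
X-c_i=b_i\eta+a_iN\quad\text{along }\zeta_i,\qquad i=1,2.
\end{equation}
\end{definition}

This says that $\Sigma$ meets the sphere of center $c_i$ and radius $\rho_i=(a_i^2+b_i^2)^{1/2}$ from the inside at a constant angle.

Parametrize $\Sigma$ conformally by $w=s+i\theta\in[0,T]\times\R/L\mathbb Z$, with $\zeta_1=\{s=T\}$ and $\zeta_2=\{s=0\}$. Write the metric as $e^{2\omega}|dw|^2$. The boundary curves are curvature lines by Joachimsthal's theorem. As in \cite{Ni}, it follows that the Hopf differential is a real constant times $dw^2$. The constant is not zero. Indeed, if $\Sigma$ were flat, its boundary would have geodesic curvature $1/b_i>0$, against the Gauss--Bonnet formula. After rescaling $w$ and choosing the sign of $N$, we therefore have
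\begin{equation}\label{liou}
N_s=-e^{-2\omega}X_s,\qquad N_\theta=e^{-2\omega}X_\theta,\qquad \omega_{ss}+\omega_{\theta\theta}=e^{-2\omega}.
\end{equation}
We always use this $N$, from which the boundary curves bend away. The \emph{contact angle} $\gamma_i\in(0,\pi)$ is defined by
\[
\cos\gamma_i=-a_i/\rho_i,\qquad \sin\gamma_i=b_i/\rho_i .
\]
Thus $\gamma_i\le\pi/2$ if and only if $a_i\le0$. Along $\zeta_i$ we define the positive functions
\[
y=e^{\omega}/b_i,\qquad z=\rho_ie^{-\omega}/b_i .
\]
We drop the index $i$ when only one boundary component is involved. Let $\partial_n=\pm\partial_s$ be the outer normal derivative. Since $\eta_\theta=e^{-\omega}(\partial_n\omega)X_\theta$, differentiating \eqref{cap} in $\theta$ gives
\begin{equation}\label{bc}
\partial_n\omega=(e^\omega-ae^{-\omega})/b=y+z\cos\gamma .
\end{equation}

\begin{lemma}\label{convex}
If $\gamma_i\le\pi/2$ and either $X$ or $N$ is injective on $\zeta_i$, then
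\begin{equation}\label{hyp}
\int_{\zeta_i}(y+z)\,d\theta<4\pi .
\end{equation}
\end{lemma}

\begin{proof}
The unit tangent $\tau=e^{-\omega}X_\theta$ satisfies $\tau_\theta=-(y+z\cos\gamma)\eta-z\sin\gamma\,N$. So the spherical curve $(X-c)/\rho$ has the following length element and geodesic curvature, the latter taken towards $\eta^*=-\cos\gamma\,\eta-\sin\gamma\,N$:
\begin{equation}\label{kg}
dl=y\sin\gamma\,d\theta,\qquad \kappa_g\,dl=(z+y\cos\gamma)\,d\theta .
\end{equation}
For the spherical curve $N$, with curvature taken towards $-\eta$, the same formulas hold with $y$ and $z$ exchanged. In both cases $\kappa_g>0$ and
\[
\int(y+z)\,d\theta=\int\kappa_g\,dl+\tan(\gamma/2)\int dl .
\]
A simple closed spherical curve with $\kappa_g>0$ is convex, so its length and its total curvature are both less than $2\pi$. Finally, $\tan(\gamma/2)\le1$.
\end{proof}

\section{The spectrum of a capillary annulus}\label{s3}

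In this section and the next, $\Sigma$ is a capillary annulus that satisfies \eqref{hyp} for $i=1,2$. The condition $\gamma_i\le\pi/2$ will not be needed until Theorem \ref{main}.

\subsection{Hill's equation}

By \eqref{liou}, the function $q=\omega_{ww}+\omega_w^2$ is holomorphic. For $\mu\in\mathbb C$, let $V_\mu$ be the space of holomorphic solutions of
\begin{equation}\label{hill}
\Psi''=(q+\mu/4)\Psi\quad\text{on the strip }[0,T]\times\R .
\end{equation}
Let $M(\mu):\Psi\mapsto\Psi(\cdot+iL)$ be the monodromy, and set $\D=\tr M$. Then $\det M=1$, and $\D$ is entire with $|\D|\le Ce^{C|\mu|^{1/2}}$.

If $g$ is the Gauss map, regarded as a meromorphic function, then $2e^\omega=|\Psi_1|^2+|\Psi_2|^2$ with $\Psi_1=(g')^{-1/2}$ and $\Psi_2=g\Psi_1$. These two functions solve a common equation $\Psi''=\tilde q\,\Psi$, and $\tilde q=e^{-\omega}(e^\omega)_{ww}=q$. Since $g$ is periodic,
\begin{equation}\label{closed}
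M(0)=\pm I .
\end{equation}
In the variables $u_1=e^{-\omega/2}\Psi$ and $u_2=2e^{\omega/2}(\Psi'-\omega_w\Psi)$, equation \eqref{hill} becomes
\[
u_s=\frac12\begin{pmatrix}-i\omega_\theta&e^{-\omega}\\ \mu e^\omega-e^{-\omega}&i\omega_\theta\end{pmatrix}u,\qquad
u_\theta=\frac i2\begin{pmatrix}\omega_s&e^{-\omega}\\ \mu e^\omega+e^{-\omega}&-\omega_s\end{pmatrix}u .
\]
In particular, $|u|^2$ is constant on the strip when $\mu=0$. Along $\zeta_1$, put
\[
v_1=u_1,\qquad v_2=\sin\gamma\,\Big(u_2-\frac{\mu b}2u_1\Big),\qquad t=\cos\gamma+\frac{\mu b^2}{2\rho}.
\]
Using \eqref{bc} and $e^{-\omega}=z\sin\gamma$, we get
\begin{equation}\label{sys}
v_\theta=\frac i2\,(y\mathsf A+z\mathsf B)\,v,\qquad
\mathsf A=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\mathsf B=\begin{pmatrix}t&1\\1-t^2&-t\end{pmatrix}.
\end{equation}
Consequently, for $\Phi\in V_{\bar\mu}$ and $\Psi\in V_\mu$, the quantity
\[
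H_1(\Phi,\Psi)=(1-t^2)\,\overline{v_1(\Phi)}\,v_1(\Psi)+\overline{v_2(\Phi)}\,v_2(\Psi)
\]
is constant along $\zeta_1$. For real $\mu$ it is an $M$-invariant Hermitian form, and so $\D$ is real on $\R$.

The substitution $w\mapsto T-w$ preserves the form of \eqref{hill}, exchanges the boundary components and replaces $M$ by $M^{-1}$. We use it to define $H_2$ and to transfer every statement about $\zeta_1$ to $\zeta_2$. At $\mu=0$ we have $H_i(\Psi,\Psi)=\sin^2\gamma_i\,|u|^2$, so $H_1$ and $H_2$ are proportional there.

The form $H_i$ degenerates when $t=\pm1$, that is, at the two points
\begin{equation}\label{poles}
\mu_i^\pm=2\rho_i(\pm1-\cos\gamma_i)/b_i^2,\qquad \mu_i^-<0<\mu_i^+ .
\end{equation}
Write $\bar y=\frac1{2\pi}\int y\,d\theta$, $\bar z=\frac1{2\pi}\int z\,d\theta$ and $p^\pm=\bar y\pm\bar z$. Hypothesis \eqref{hyp} says that $p^+<2$. At $\mu^\pm$ the system \eqref{sys} is triangular, and it has the solution
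\begin{equation}\label{special}
v=\Big(\exp\frac i2\int(y\pm z)\,d\theta,\ 0\Big),\qquad\text{with multiplier }e^{i\pi p^\pm}.
\end{equation}
This solution spans the kernel of $H_1$. In particular, $\D(\mu^\pm)=2\cos\pi p^\pm$.

\subsection{Reality of the spectrum}

\begin{lemma}\label{real}
We have $M(0)=-I$ and $|p^-|<1<p^+$. All zeros of $\D^2-4$ are real. There is at most one point of $(-\infty,\mu^+]$ at which $\D=2$.
\end{lemma}

\begin{proof}
Note that $\mathsf A^2=\mathsf B^2=I$ and $(\mathsf A+\mathsf B)^2=2(1+t)I$. For $t\ne-1$, conjugation by $\mathsf A+\mathsf B$ exchanges $\mathsf A$ and $\mathsf B$. So exchanging $y$ and $z$ in \eqref{sys} affects neither $\D$ nor \eqref{closed}, and we may assume that $0\le p^-<p^+<2$.

Let $\mathcal H_\pm$ be the space of smooth functions with $h(\theta+L)=\pm e^{-i\pi\bar y}h(\theta)$. Give it the inner product of $L^2([0,L],z\,d\theta)$. The operator $D=-2iz^{-1}\partial_\theta$ is symmetric and has an orthonormal eigenbasis with eigenvalues $(n-\bar y)/\bar z$. Here $n$ runs over the even integers for $\mathcal H_+$ and over the odd integers for $\mathcal H_-$.

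If $\D=\pm2$, then \eqref{sys} has a solution $v\neq0$ with $v(\theta+L)=\pm v(\theta)$. Put $\varepsilon=\exp(-\frac i2\int_0^\theta y)$ and $h=\varepsilon v_1\in\mathcal H_\pm$. Then
\begin{equation}\label{pencil}
(t-D)h=-\varepsilon v_2,\qquad (D^2-1)h=\frac{2y}z\,(t-D)h .
\end{equation}
In particular $h\ne0$, and we call $h$ an eigenfunction with eigenvalue $t$. Define two Hermitian forms on $\mathcal H_\pm$:
\begin{align*}
J(h_1,h_2)&=\langle(D^2-1)h_1,h_2\rangle,\\
J'(h_1,h_2)&=\langle Dh_1,(D^2-1)h_2\rangle+\Big\langle\frac z{2y}(D^2-1)h_1,(D^2-1)h_2\Big\rangle .
\end{align*}
By \eqref{pencil}, an eigenfunction satisfies $J'(h,\cdot)=tJ(h,\cdot)$. Hence eigenfunctions with eigenvalues $t_1\ne\bar t_2$ are $J$-orthogonal.

The form $J$ is diagonal in the eigenbasis of $D$, and it is positive on the $n$-th mode unless $p^-\le n\le p^+$. So on $\mathcal H_+$ it is nonnegative, with kernel of dimension at most one. On $\mathcal H_-$ it is positive definite on the hyperplane where the mode $n=1$ is absent.

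\emph{Step 1: the point $\mu=0$.} By \eqref{closed}, the eigenfunctions at $\mu=0$ span a plane. On this plane $J(h,h)=-2\int y\,v_2\bar v_1\,d\theta$. Since $|t|<1$, the conserved form $(1-t^2)|v_1|^2+|v_2|^2$ is positive definite. Take a basis of solutions that is orthonormal for it. The rows of a unitary matrix are orthogonal, so the sum of $v_2\bar v_1$ over this basis vanishes for each $\theta$. Thus $J$ has trace zero on the plane. It cannot vanish identically on a plane, so some eigenfunction $h_0$ has $J(h_0,h_0)<0$. This forces $h_0\in\mathcal H_-$ and $p^-<1<p^+$. In particular $M(0)=-I$.

\emph{Step 2: reality.} Let $h$ be an eigenfunction with $t\notin\R$, so that $J(h,h)=0$. If $h\in\mathcal H_-$, then also $J(h,h_0)=0$. Then $J\le0$ on the plane spanned by $h$ and $h_0$, which is impossible. If $h\in\mathcal H_+$, then $(D^2-1)h=0$. Now \eqref{pencil} gives $Dh=th$, and $t$ is real after all.

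\emph{Step 3: counting.} For $h\in\mathcal H_+$, put $G=\exp(\frac i2\int_0^\theta z)\,(D-1)h$. The map $h\mapsto G$ is injective because $p^+$ is not an even integer. With $\tilde D=-2iy^{-1}\partial_\theta$, we have
\[
(J'-J)(h,h)=\int_0^L\Big(G\,\overline{\tilde DG}+\tfrac12|\tilde DG|^2\Big)\,y\,d\theta .
\]
Since $G(\theta+L)=e^{-i\pi p^-}G(\theta)$, the relevant eigenvalues of $\tilde D$ are $d_n=(n-p^-)/\bar y$ with $n$ even. We have $d_n+d_n^2/2>0$ unless $-p^+\le n\le p^-$, that is, unless $n=0$. So $J'-J$ is positive definite on a hyperplane of $\mathcal H_+$. Two eigenfunctions in $\mathcal H_+$ with distinct eigenvalues $t_1,t_2\le1$ would span a plane on which $J'-J\le0$. This proves the last assertion.
\end{proof}

\subsection{Bands and gaps}

\begin{lemma}\label{asym}
\begin{enumerate}
\item[(a)] For $\mu=-\kappa^2$ with $\kappa\to+\infty$, the monodromy has eigenvectors $\Psi_\pm$ with eigenvalues $\exp(\mp\kappa L/2+o(1))$. They have no zeros, and $2\Psi_\pm'/\Psi_\pm=\pm i\kappa+O(1/\kappa)$ uniformly on the strip.
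\item[(b)] For large positive $\mu$, no $\Psi\ne0$ satisfies $H_1(\Psi,\Psi)=H_2(\Psi,\Psi)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mu=k^2$. The function $\varphi=(k\Psi-2\Psi')/(k\Psi+2\Psi')$ satisfies
\begin{equation}\label{ric}
\varphi'=-k\varphi-\frac qk\,(1+\varphi)^2 .
\end{equation}

(a) For $k=i\kappa$ this reads $\varphi_\theta=\kappa\varphi-q\kappa^{-1}(1+\varphi)^2$. For a suitable $C$, the backward flow maps the disk $|\varphi|\le C\kappa^{-2}$ into itself. So on each line $s=\mathrm{const}$ there is a periodic solution in this disk. It corresponds to an eigenvector of $M$ with eigenvalue $\exp(-\kappa L/2+o(1))$. That eigenvalue is simple, so the eigenvector is the same on all the lines. The choice $k=-i\kappa$ gives $\Psi_-$.

(b) For real $\mu$ we have
\[
H_1(\Psi,\Psi)=\sin^2\gamma\,\big((1+\mu a)|u_1|^2-\mu b\re(\bar u_1u_2)+|u_2|^2\big).
\]
If this vanishes, then $|\re(\bar\Psi\Psi')|\le C(|\Psi|^2+k^{-2}|\Psi'|^2)$ on $\zeta_1$. Hence $|\varphi|=1+O(1/k)$ on $\zeta_1$, and likewise on $\zeta_2$. On the other hand, \eqref{ric} gives $\partial_s|\varphi|\le-k/4$ wherever $1/2\le|\varphi|\le2$. For large $k$ it follows that $|\varphi|\le1/2$ on $\zeta_1$, a contradiction.
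\end{proof}

\begin{proposition}\label{bands}
There are an integer $\mathfrak g\ge0$ and real numbers $e_0<e_1<\dots<e_{2\mathfrak g}$ such that
\[
\{\mu\in\R:|\D(\mu)|\le2\}=[e_0,e_1]\cup[e_2,e_3]\cup\dots\cup[e_{2\mathfrak g},\infty).
\]
The point $e_0$ is a simple zero of $\D-2$, and $e_0\le\mu_i^-$. If $\mathfrak g\ge1$, then $e_1>\mu_i^+$ and
\begin{equation}\label{sumrule}
\frac1{|e_0|}\ge\frac1{e_1}+\frac1{e_2}.
\end{equation}
\end{proposition}

We call these intervals \emph{bands}, and the $\mathfrak g$ open intervals between them \emph{gaps}.

\begin{proof}
We begin with a classical argument (cf.\ \cite{MO}). The functions $\D\mp2$ have order at most $1/2$ and only real zeros. By Hadamard's theorem, $\D'/(\D\mp2)=\sum(\mu-e)^{-1}$, where $e$ runs over the zeros. This sum has negative derivative. So at a real critical point we have $(\D\mp2)\D''<0$ whenever $\D\ne\pm2$. Therefore every real critical point is a nondegenerate maximum with $\D\ge2$ or a nondegenerate minimum with $\D\le-2$.

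From $M(0)=-I$ and $\det M=1$ we get $\D(0)=-2$ and $\D'(0)=0$. By Lemma \ref{asym}(a), $\D$ tends to $+\infty$ exponentially in $|\mu|^{1/2}$ as $\mu\to-\infty$. In particular $\D-2$ has infinitely many zeros. By Lemma \ref{real}, exactly one of them, $e_0<0$, lies in $(-\infty,\mu_i^+]$. Let $e'\le e''$ be the next two, counted with multiplicity, so that $e'>\mu_i^+$. By the description of the critical points, $\D'<0$ on $(-\infty,0)$ and $\D'>0$ on $(0,e')$. Hence $e_0$ is simple. Since $|\D(\mu_i^-)|\le2$, we also have $e_0\le\mu_i^-$. Evaluating $\D'/(\D-2)$ at $0$ shows that the reciprocals of the zeros of $\D-2$ add up to zero. Therefore
\[
1/|e_0|\ge1/e'+1/e''.
\]

If $\mu$ is real and $|\D(\mu)|>2$, the eigenvalues of $M$ do not have modulus one. Its eigenvectors are then null for both $H_1$ and $H_2$. By Lemma \ref{asym}(b) this does not happen for large $\mu$, so there are finitely many gaps. If $\mathfrak g\ge1$, the first gap either equals $(e',e'')$ or lies to the right of $e''$. This gives $e_1>\mu_i^+$ and \eqref{sumrule}.
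\end{proof}

Since $\D\ne\pm2$ in the upper half-plane, we can write $\D=2\cos\pi p$ there, with $p$ holomorphic and continuous up to $\R$. We choose the branch for which $p(e_0)=0$ and $p\in i\R_+$ on $(-\infty,e_0)$. Then $p$ is real on the first band and increases from $0$ to $2$ on $[e_0,e']$, with $p(0)=1$. By Lemma \ref{real} and \eqref{special},
\begin{equation}\label{pvalues}
p(\mu_i^+)=p_i^+,\qquad p(\mu_i^-)=|p_i^-| .
\end{equation}
We write $\Psi_\pm$ for the eigenvectors of $M$ with eigenvalues $e^{\pm i\pi p}$, in agreement with Lemma \ref{asym}. We also put
\[
\sigma_i=\operatorname{sign}p_i^-\in\{-1,0,1\}.
\]
Note that $\sigma_i=0$ exactly when $\mu_i^-=e_0$.

\section{Comparison of the boundary components}\label{s4}

\subsection{The comparison function}

For $\im\mu>0$, let $\Phi_\pm\in V_{\bar\mu}$ be the eigenvectors of $M(\bar\mu)$ with eigenvalues $\overline{e^{\mp i\pi p}}$. Invariance under the monodromy gives $H_i(\Phi_\pm,\Psi_\mp)=0$. Define
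\[
E(\mu)=\frac{H_1(\Phi_+,\Psi_+)}{H_1(\Phi_-,\Psi_-)}\cdot\frac{H_2(\Phi_-,\Psi_-)}{H_2(\Phi_+,\Psi_+)} .
\]
This does not depend on how the eigenvectors are normalized. It is holomorphic and has no zeros in the upper half-plane.

\begin{lemma}\label{E}
Near each real point $\mu_0$, the function $E$ is meromorphic in $\sqrt{\mu-\mu_0}$. It is finite and nonzero at $\mu_0$ unless $\mu_0$ is one of the $\mu_i^\pm$. Moreover:
\begin{enumerate}
\item[(a)] $E(0)=1$, and $\big|\log|E|\big|\le C|\mu|^{1/2}$ for large $|\mu|$;
\item[(b)] $E$ is real on the bands, and $|E|=1$ on the gaps and on $(-\infty,e_0)$;
\item[(c)] the $i$-th factor of $E$ has a simple zero at $\mu_i^+$. At $\mu_i^-$ it has a simple zero if $\sigma_i=1$ and a simple pole if $\sigma_i=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $V_\mu$ with $\mathbb C^2$ through initial data at a fixed point. Then $H_i$ is a matrix of entire functions bounded by $Ce^{C|\mu|^{1/2}}$, and $\det H_i$ is a nonzero constant times $1-t_i^2$. Since $E$ is the ratio of the eigenvalues of $H_2^{-1}H_1$,
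\[
E+E^{-1}+2=\frac{(\tr H_2^{-1}H_1)^2}{\det(H_2^{-1}H_1)} .
\]
This gives the opening assertions and the bound in (a). It also gives $E(0)=1$, because $H_1$ and $H_2$ are proportional at $\mu=0$.

Let $\mu$ be real. If $|\D|<2$ we can take $\Phi_\pm=\Psi_\pm$, and if $|\D|>2$ we can take $\Phi_\pm=\Psi_\mp$. As $H_i$ is Hermitian, (b) follows.

At the points in (c) we have $|\D|<2$, so the eigenvectors can be chosen analytic nearby. In this basis $H_1$ is diagonal, and its determinant has a simple zero. By \eqref{special} and \eqref{pvalues}, the kernel of $H_1$ at $\mu_1^+$ is spanned by $\Psi_+$. At $\mu_1^-$ it is spanned by $\Psi_+$ if $\sigma_1=1$, and by $\Psi_-$ if $\sigma_1=-1$. This proves (c) for $i=1$. The substitution $w\mapsto T-w$ exchanges $\Psi_+$ and $\Psi_-$, which gives (c) for $i=2$.
\end{proof}

\subsection{The argument of the comparison function}

\begin{lemma}\label{arg}
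There is a branch $F$ of $\log E$ such that
\[
F(-\kappa^2)=2iT\kappa+o(1)\quad\text{as }\kappa\to+\infty,\qquad
\lim_{\mu\uparrow e_0}F(\mu)=i\pi(2+\sigma_1+\sigma_2).
\]
\end{lemma}

\begin{proof}
Let $\mu\le e_0$, so that $t\le-1$ on both boundary components. For $\mu<e_0$ the solutions $\Psi_\pm$ are null for $H_1$ and $H_2$. Since $\D'(e_0)\ne0$, we have $M(e_0)\ne I$. So, as $\mu\uparrow e_0$, both eigenlines converge to the unique eigenline of $M(e_0)$, which is null as well. A null solution satisfies $|v_2|=\sqrt{t^2-1}\,|v_1|$, and hence it cannot vanish on the boundary. By the argument principle, the number of zeros of $\Psi_\pm$ in the annulus is constant for $\mu\in(-\infty,e_0]$. By Lemma \ref{asym}(a), this number is zero.

For $\mu<e_0$, let $\chi_\pm$ be the value of $v_2/v_1$ for $\Psi_\pm$ at $w=T$. These two numbers are distinct and have modulus $\sqrt{t^2-1}$. So $\chi_+/\chi_-=e^{i\delta_1}$ with $\delta_1\in(0,2\pi)$, and
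\[
H_1(\Psi_-,\Psi_+)=\overline{v_1(\Psi_-)}\,v_1(\Psi_+)\,(t^2-1)(e^{i\delta_1}-1).
\]
The first factor of $E$ is this number divided by its conjugate, namely
\[
-\exp i\big(\delta_1+2\arg(\Psi_+/\Psi_-)(T)\big).
\]
In the same way, the second factor is $-\exp i\big(\delta_2+2\arg(\Psi_-/\Psi_+)(0)\big)$ with $\delta_2\in(0,2\pi)$. We can therefore define $F$ on $(-\infty,e_0)$ by
\begin{equation}\label{Fneg}
F=i(\delta_1+\delta_2)+2i\im\int_0^T\Big(\frac{\Psi_+'}{\Psi_+}-\frac{\Psi_-'}{\Psi_-}\Big)\,ds .
\end{equation}

For $\mu=-\kappa^2$ with $\kappa\to+\infty$, Lemma \ref{asym}(a) gives $\chi_\pm=\sin\gamma\,(\kappa^2b/2\pm i\kappa e^\omega+O(1))$. Thus $e^{i\delta_1}=1+4iy/\kappa+O(\kappa^{-2})$, and $\delta_1\to0$. Likewise $\delta_2\to0$. The last term of \eqref{Fneg} is $2iT\kappa+o(1)$. This proves the first formula.

As $\mu\uparrow e_0$, the integral in \eqref{Fneg} tends to zero, because $\Psi_+$ and $\Psi_-$ tend to the same solution and that solution has no zeros. It remains to prove that $\delta_1\to\pi(1+\sigma_1)$; the case of $\delta_2$ is symmetric.

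Let $(m_{jk})$ be the monodromy matrix of \eqref{sys} based at $w=T$. Put $m=(m_{11}-m_{22})/(2i)$, an entire function of $\mu$. For real $\mu$ the matrix preserves $H_1$ and has determinant one. Hence $m_{22}=\bar m_{11}$ and $m_{21}=(t^2-1)\bar m_{12}$. It follows that $m$ is real and that
\begin{equation}\label{m}
m^2=\sin^2\pi p+(t^2-1)|m_{12}|^2 .
\end{equation}
For $\mu<e_0$ we have $m_{11}+m_{12}\chi_\pm=e^{\pm i\pi p}$. This gives $\chi_+/\chi_-=(m-\sin\pi p)/(m+\sin\pi p)$, that is,
\[
\delta_1=2\pi-2\arg\big(m+i\sinh\pi|p|\big),\qquad\text{with }\arg\in(0,\pi).
\]
Also, $m(\mu_1^-)=\sin\pi p_1^-$ by \eqref{special}.

If $\sigma_1=0$, then $m(e_0)=0$. So $m=O(\mu-e_0)=O(|p|^2)$ and $\delta_1\to\pi$. If $\sigma_1\ne0$, then \eqref{m} shows that $m\ne0$ on $(e_0,\mu_1^-]$. Moreover $m(e_0)\ne0$, since otherwise \eqref{m} would give $m_{12}=m_{21}=0$ and $M(e_0)=I$. So $m(e_0)$ has the sign $\sigma_1$, and again $\delta_1\to\pi(1+\sigma_1)$.
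\end{proof}

\begin{proposition}\label{F}
Suppose that $\mathfrak g\ge1$. Then $F=O(|\mu|^{1/2})$ at infinity. The function $\im F$ is constant on each band other than the first, and it vanishes on the last band. On the first band, $\im F=\pi(n_1+n_2)$, where
\[
n_i=1+\sigma_i\ \text{ on }(e_0,\mu_i^-),\qquad n_i=1\ \text{ on }(\mu_i^-,\mu_i^+),\qquad n_i=0\ \text{ on }(\mu_i^+,e_1).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{E}, $F$ is continuous at $e_0$, and $\im F$ is locally constant on the bands away from the points $\mu_i^\pm$. As $\mu$ increases, $\im F$ drops by $\pi$ at a simple zero of $E$ and rises by $\pi$ at a simple pole. Together with Lemmas \ref{E}(c) and \ref{arg}, this gives the formula on the first band.

Let $K$ be the value of $\im F$ on the last band. Regard $F-iK$ as a function of $k=\sqrt\mu$ in the first quadrant. For large $|k|$ it is real on the real axis and imaginary on the imaginary axis. By Schwarz reflection it extends to an odd holomorphic function on the exterior of a disk. Its real part is $O(|k|)$, so $F=iK+ck+O(1/k)$ for some constant $c$. Comparing with Lemma \ref{arg}, we find $c=2T$ and $K=0$.
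\end{proof}

\subsection{Rigidity}

\begin{theorem}\label{main}
Let $\Sigma$ be a capillary annulus that satisfies \eqref{hyp} and $\gamma_i\le\pi/2$ for $i=1,2$. Then $\Sigma$ is a piece of a catenoid bounded by two parallel circles.
\end{theorem}

\begin{proof}
By \eqref{poles} and Proposition \ref{bands}, the assumption on the angles gives
\begin{equation}\label{order}
e_0\le\mu_i^-\le-\mu_i^+ .
\end{equation}

\emph{Claim A: there are no gaps.} Suppose that $\mathfrak g\ge1$. The polynomial
\[
S(\mu)=(\mu-e_0)\prod_{j=1}^{2\mathfrak g}(e_j-\mu)
\]
is positive inside the bands and negative off them. Choose a real polynomial $P\ne0$ of degree at most $\mathfrak g-1$ that satisfies the $\mathfrak g-1$ linear conditions
\begin{equation}\label{periods}
\int_{e_{2j}}^{e_{2j+1}}\frac{P(\mu)\,d\mu}{\mu\sqrt{S(\mu)}}=0,\qquad 1\le j\le\mathfrak g-1 .
\end{equation}
Then $P$ has a zero $d_j$ inside each of these bands, so we may take $P=\prod_j(d_j-\mu)$. Let $W=P/\sqrt S$ in the upper half-plane, with the branch that is positive on the first band. It is real on the bands, imaginary on the rest of $\R$, and $O(|\mu|^{-3/2})$ at infinity.

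Apply Cauchy's theorem to $FW/\mu$ in the upper half-plane, indenting the contour at $0$, and take imaginary parts.
\begin{itemize}
\item The singularities at the $e_j$ and the $\mu_i^\pm$ are integrable, and the integrand is $O(|\mu|^{-2})$ at infinity.
\item The indentation contributes $-i\pi F(0)W(0)$. This is real because $E(0)=1$.
\item Off the bands both $F$ and $W$ are imaginary, so the integrand is real.
\item The bands other than the first contribute nothing, by Proposition \ref{F} and \eqref{periods}.
\end{itemize}
What remains is the identity
\begin{equation}\label{identity}
\sum_{i=1}^2\left((1+\sigma_i)\int_{e_0}^{\mu_i^-}\frac{W\,d\mu}{\mu}
+\int_{\mu_i^-}^{-\mu_i^+}\frac{W\,d\mu}{\mu}
+\int_0^{\mu_i^+}\frac{W(x)-W(-x)}x\,dx\right)=0 .
\end{equation}
By \eqref{order}, the first two terms in the parentheses are nonpositive. We show that the third is negative. On the first band,
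\[
W=\frac1{\sqrt{S_1(\mu)}}\prod_{j=1}^{\mathfrak g-1}\frac{d_j-\mu}{\sqrt{(e_{2j+1}-\mu)(e_{2j+2}-\mu)}},\qquad S_1=(\mu-e_0)(e_1-\mu)(e_2-\mu).
\]
Each factor of the product is positive and decreasing, because $d_j<e_{2j+1}$. Furthermore, \eqref{sumrule} gives
\[
S_1(x)-S_1(-x)=2x\big(e_1e_2-|e_0|(e_1+e_2)\big)+2x^3>0\qquad\text{for }x>0 .
\]
Hence $W(x)<W(-x)$ for $0<x<\mu_i^+$. This contradicts \eqref{identity} and proves Claim A.

\emph{Claim B: $\omega$ does not depend on $\theta$.} Since $\mathfrak g=0$, the function $p$ is real on $(e_0,\infty)$ and imaginary on $(-\infty,e_0)$. By reflection it is an odd entire function of $\sqrt{\mu-e_0}$. The growth bound for $\D$ shows that its imaginary part grows at most linearly in that variable, so it is linear. Lemma \ref{asym}(a) determines the slope:
\[
p=\frac L{2\pi}\sqrt{\mu-e_0}.
\]
Using \eqref{pvalues} and \eqref{poles}, we obtain
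\[
4\bar y\bar z=(p^+)^2-(p^-)^2=\Big(\frac L{2\pi}\Big)^2(\mu^+-\mu^-)=\Big(\frac L{2\pi}\Big)^2\,\frac{4\rho}{b^2}.
\]
Since $yz=\rho/b^2$, this says that $\int y\,d\theta\int y^{-1}d\theta=L^2$. By the equality case of the Cauchy--Schwarz inequality, $y$ is constant. By \eqref{bc}, both $\omega$ and $\omega_s$ are then constant on $\zeta_1$. So $\omega_\theta$ solves a linear elliptic equation with zero Cauchy data, and it vanishes by unique continuation. This proves Claim B.

By \eqref{liou} and Claim B, translations in $\theta$ preserve both fundamental forms. They are therefore induced by a one-parameter group of rigid motions with closed orbits, that is, by rotations about an axis. So $\Sigma$ is a piece of a catenoid.
\end{proof}

\section{Overdetermined solutions}\label{s5}

\subsection{Nonpositive Dirichlet data}

\begin{proof}[Proof of Theorem A(i)]
By \cite{KN}, the boundary is analytic and $\xi$ is smooth up to it. Following \cite{So1}, consider $X=\nabla\xi+\xi x$. Its differential is the symmetric traceless endomorphism $\nabla^2\xi+\xi\,\mathrm{Id}$ of $T\s^2$. The map $X$ is harmonic and weakly conformal, it has unit normal $N=x$, and its Hopf differential is holomorphic.

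Along $\Gamma_i$ we have $X=b_i\nu+a_ix$. Differentiating this shows that the tangent to $\Gamma_i$ is an eigenvector of $dX$. Call its eigenvalue $\lambda$; then $dX(\nu)=-\lambda\nu$. So, in a conformal parametrization of $\Omega$ by a cylinder, the Hopf differential is a real constant times $dw^2$.

Suppose that this constant is zero. Then $\xi$ is the restriction of a linear function and $\Omega$ is a band between two of its level circles. Thus $b_1$ and $b_2$ have opposite signs, a contradiction. Hence $X$ is an immersion, and $\lambda$ has the same sign on both boundary components.

The nonconstant subharmonic function $|X|^2$ attains its maximum on some $\Gamma_i$. There, Hopf's lemma gives $0>\langle X,dX(\nu)\rangle=-b_i\lambda$. So $\lambda>0$. It follows that $\eta=\nu$, and that $N=x$ is the normal fixed in \eqref{liou}. Thus $X$ is a capillary annulus with $c_i=0$ and $\gamma_i\le\pi/2$, and its Gauss map is injective.

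By Lemma \ref{convex} and Theorem \ref{main}, $X$ is a piece of a catenoid bounded by parallel circles. These circles lie on spheres centered at the origin, so the axis passes through the origin. Therefore $\Omega$ and $\xi=\langle X,N\rangle$ are rotationally symmetric.
\end{proof}

\subsection{Positive Dirichlet data}

\begin{proposition}\label{examples}
For every sufficiently small $\alpha>0$ there is a nonrotational embedded capillary annulus with $c_1=c_2=0$, $a_1=a_2=\alpha$ and $b_1=b_2=1$. Its Gauss map is injective and its support function is positive.
\end{proposition}

\begin{proof}
We use Weierstrass data of the type considered in \cite{FHM}, together with Wente's description \cite{W1} of spherical curvature lines.

\emph{Step 1: the surface.} For $\Lambda>1$ and $r>0$, put $Q(f)=(f-1)(1-f/\Lambda)(1+f/r)$. Let $f(w)$ be the elliptic function with $f'^2=-Q(f)$ and $f(0)=1$. On the imaginary axis it oscillates between $1$ and $\Lambda$, with some half-period $K$. The substitution $1/f=v=\frac12(1+\Lambda^{-1})+\frac12(1-\Lambda^{-1})\cos\phi$ gives
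\[
I:=\int_0^K\frac{d\theta}{f(i\theta)}=\int_0^\pi\Big(\frac v{v+1/r}\Big)^{1/2}d\phi .
\]
This increases from $0$ to $\pi$ as $r$ goes from $0$ to $\infty$. For $1/r=1+1/\Lambda$, the integrand equals $\big((1+\epsilon\cos\phi)/(3+\epsilon\cos\phi)\big)^{1/2}$ with $\epsilon=(\Lambda-1)/(\Lambda+1)$. By concavity its integral is strictly decreasing in $\epsilon\in[0,1]$, and it equals $\pi/2$ at $\epsilon=1$. So the condition $I=\pi/2$ determines a continuous function $r=r(\Lambda)$ with
\begin{equation}\label{r}
1/r>1+1/\Lambda,\qquad r\to1\ \text{ as }\Lambda\to\infty .
\end{equation}

On the real axis, $f$ vanishes at $s_0=\int_0^1(-Q)^{-1/2}df$. This number tends to $\pi/2$, and we take $\Lambda$ so large that $s_0<3$. The poles of $f$ nearest to the imaginary axis lie on the lines $|s|=\int_{-r}^1(-Q)^{-1/2}df>s_0$. Let $|s|<s_*$ be the widest strip on which $\re f>0$. Then $0<s_*\le s_0$, and $\re f$ vanishes somewhere on the line $s=s_*$.

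On this strip, consider the minimal surface $X$ with Gauss map $g=\exp\int_0^wdw/f$ and height differential $f\,dw$. With the appropriate normal it satisfies \eqref{liou}, and
\[
e^\omega=|f|\cosh\log|g|,\qquad X_3=\int_0^s\re f\,ds,\qquad N_3=-\tanh\log|g| .
\]
The surface is symmetric in the plane $\{x_3=0\}$ under $s\mapsto-s$. Since $I=\pi/2$, the translation $\theta\mapsto\theta+2K$ acts as a rotation by $\pi$ about a vertical line, which we take to be the $x_3$-axis. So $X$ is well defined for $\theta\in\R/4K\mathbb Z$.

The derivative $1/f$ of $\log g$ has positive real part on a convex set, so $\log g$ is injective. As $\log g(w+4iK)=\log g(w)+2\pi i$, the Gauss map is injective on the annulus. With $\eta=e^{-\omega}X_s$, we also have
\begin{equation}\label{signs}
X_3>0,\qquad N_3<0,\qquad \eta_3=e^{-\omega}\re f>0\qquad\text{for }0<s<s_* .
\end{equation}

\emph{Step 2: spherical curvature lines.} Write $Q=-1-2B_1f+\delta f^2-2A_1f^3$. Then $2A_1=1/(\Lambda r)$ and $2B_1=1/r-1-1/\Lambda$. By \eqref{r}, the numbers $A_1$ and $B_1$ are positive and tend to $0$, while $\delta\to1$. Let $A(s),B(s)$ solve Wente's system
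\[
A''=(8AB-\delta)A,\qquad B''=(8AB-\delta)B+2A,
\]
with $A(0)=B(0)=0$, $A'(0)=A_1$ and $B'(0)=B_1$. For large $\Lambda$ the solution exists on $[0,3]$. There $(A,B)\to0$ uniformly and $A/A_1\to\sin s$ in $\mathcal C^1$. So $A>0$ on $(0,3]$. Since $(AB'-A'B)'=2A^2$, the quotient $B/A$ increases from the value $B_1/A_1>0$. We claim that
\begin{equation}\label{wente}
\omega_s=Ae^\omega-Be^{-\omega}\qquad\text{for }0\le s<s_* .
\end{equation}
To see this, let $\tilde\omega$ solve \eqref{wente} near $s=0$ with $e^{\tilde\omega(0,\theta)}=f(i\theta)$. The function
\[
Z=\tilde\omega_\theta^2+A^2e^{2\tilde\omega}+2A'e^{\tilde\omega}+6AB-\delta+2B'e^{-\tilde\omega}+(1+B^2)e^{-2\tilde\omega}
\]
vanishes at $s=0$. Wente's system gives $Z_s=2(Ae^{\tilde\omega}+Be^{-\tilde\omega})Z$, so $Z=0$. Differentiating $Z=0$ in $\theta$ and \eqref{wente} in $s$, we find that $\tilde\omega$ solves the Liouville equation in \eqref{liou}. It has the same Cauchy data on $s=0$ as $\omega$. The claim follows by analyticity. By \eqref{wente}, $\omega_\theta$ solves a linear equation in $s$, so it does not vanish identically on any line $s=\mathrm{const}$.

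\emph{Step 3: the centers.} For $0<s<s_*$ put $b=1/A$ and $a=B/A>0$. By \eqref{wente}, the point $X-b\eta-aN$ does not depend on $\theta$. It is then fixed by the rotation above, so
\begin{equation}\label{center}
X-b\eta-aN=(0,0,c(s)).
\end{equation}
The $s$-derivative of the left side has component $b\,\omega_\theta$ along $e^{-\omega}X_\theta$. Hence $c'$ never vanishes.

As $s\to0$ we have $b\to\infty$ and $\eta_3\to1$, while $a$ stays bounded. So $c\to-\infty$. Next, approach a zero of $\re f$ on the line $s=s_*$, keeping $\theta$ fixed. Then $\eta_3\to0$. This is clear if $f\ne0$ at that point; otherwise $f'=-1$ there and $|g|\to\infty$. By \eqref{signs}, $c=X_3-b\eta_3-aN_3$ is therefore positive near $s_*$.

So $c$ has a unique zero $T\in(0,s_*)$, and it depends continuously on $\Lambda$. The piece $\Sigma=\{|s|\le T\}$ is a nonrotational capillary annulus with $c_1=c_2=0$, and with $a/b=B(T)$ on both boundary curves. The number $B(T)$ is positive, continuous in $\Lambda$, and tends to $0$. It therefore takes all sufficiently small positive values. A dilation makes $b=1$.

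\emph{Step 4: embeddedness.} For $0<s\le T$ we have $c\le0$. By \eqref{signs} and \eqref{center},
\[
\langle X,N\rangle=cN_3+a\ge a,\qquad (X\times X_\theta)_3=\pm e^\omega(bN_3-a\eta_3)\ne0 .
\]
Since $a(s)$ has a positive limit at $s=0$, the support function is positive on all of $\Sigma$. So the radial projection $X/|X|$ is a local diffeomorphism. On $s=0$ we have $(X\times X_\theta)_3=\pm e^\omega\langle X,N\rangle\ne0$, and $X$ winds once around the axis because $N$ does. Thus the longitude of $X$ maps every curve $s=\mathrm{const}$ diffeomorphically onto the circle, and $s$ and the longitude are global coordinates on $\Sigma$. Along a curve of constant longitude the latitude of $X/|X|$ is strictly monotone, because the radial projection is a local diffeomorphism. Hence $X/|X|$ is injective and $\Sigma$ is embedded.
\end{proof}

\begin{proof}[Proof of Theorem A(ii)]
Let $\Sigma$ be as in Proposition \ref{examples}. Put $\Omega=N(\Sigma)$ and $\xi=\langle X,N\rangle\circ N^{-1}$. Then $\xi>0$, $\Delta\xi+2\xi=0$, and $\nabla\xi=X-\xi N$. By \eqref{liou}, the inner normal of $\Omega$ is $\eta$. So \eqref{cap} gives $\xi=\alpha$ and $\partial\xi/\partial\nu=1$ on $\partial\Omega$. The solution is not rotationally symmetric, since $\Sigma$ is not.
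\end{proof}

\section{Geometric application}\label{s6}

\begin{proof}[Proof of Theorem B]
The boundary curves are simple and $\gamma_i\le\pi/2$, so Lemma \ref{convex} gives \eqref{hyp}. Now apply Theorem \ref{main}.
\end{proof}

To deduce Corollary C, we have to identify the contact angle of Section \ref{s2} with the angle measured from the disks. We use H. Kneser's theorem \cite{Kn}: a smooth simple closed plane curve has an osculating circle contained in the closed region that it bounds. By stereographic projection, the same holds for a smooth disk in $\s^2$.

\begin{lemma}\label{angle}
Let $\Sigma$ be a capillary annulus in the unit ball whose boundary curves bound disjoint closed disks $D_1,D_2\subset\s^2$. Then $\gamma_i$ is the angle between the inner conormals of $\Sigma$ and $D_i$.
\end{lemma}

\begin{proof}
The vector $\eta^*$ in \eqref{kg} is tangent to $\s^2$, normal to $\zeta_i$, and makes the angle $\gamma_i$ with $-\eta$. So it suffices to show that $\eta^*$ points into $D_i$. Suppose that it does not. Then the angle between $\Sigma$ and $D_i$ is $\gamma'=\pi-\gamma_i$. By \eqref{kg}, the geodesic curvature of $\zeta_i$ towards $D_i$ is everywhere less than $-\cot\gamma_i=\cot\gamma'$.

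By Kneser's theorem, $D_i$ contains a spherical cap that osculates $\zeta_i$ at some point. Its angular radius $r$ satisfies $\cot r<\cot\gamma'$, so $r>\gamma'$. The boundary of $\Sigma$ avoids the open cap. By the convex hull property, $\Sigma$ lies in the closed half-space that is bounded by the plane of the osculating circle and does not contain the cap. This plane makes the angle $r$ with the cap. Hence $\gamma'\ge r$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary C]
The first assertion follows from Lemma \ref{angle} and Theorem B. For the second, rescale the annuli of Proposition \ref{examples} so that their boundaries lie on $\s^2$. They lie in the ball by the convex hull property. By Lemma \ref{angle}, their angle with the disks satisfies $\cot\gamma=-\alpha$. This gives every $\gamma>\pi/2$ sufficiently close to $\pi/2$.
\end{proof}

\end{document}
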